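\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathbf H}
\newcommand{\T}{\mathcal T}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\algo}[2]{\par\medskip\noindent\fbox{\parbox{0.97\textwidth}{\texttt{#1}:\begin{itemize}#2\end{itemize}}}\par\medskip}

\title{Higher-order Goldreich--Levin in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a Goldreich--Levin algorithm of every degree in which the running time and the correlation are both polynomial. Given query access to a 1-bounded function $f\colon\F_p^n\to\mathbb C$ with $\|f\|_{U^k}\ge\ep$, where $p\ge k$ or $k\le4$, it runs in time $(n/\ep)^{O(1)}$ and finds a polynomial phase of degree at most $k-1$ whose correlation with $f$ is at least $\ep^{O(1)}$. The cubic algorithm of Kim, Li and Tidor treats $k=4$ and loses an exponential of a quasipolynomial in $1/\ep$. For $k\ge5$, even the existence of such a phase was known only with quasipolynomial bounds.

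The main tool is an algorithmic polynomial Freiman--Ruzsa theorem for maps into spaces of tensors, valid for every prime. As an application we self-correct Reed--Muller codes of every degree $d<p$ from agreement $1/p+\ep$ in polynomial time.
\end{abstract}

\maketitle

\section{Introduction}

The Goldreich--Levin algorithm \cite{GL} finds the large Fourier coefficients of a function on $\F_p^n$ in time polynomial in $n$ and in the inverse of the threshold. It is a basic tool in learning theory and cryptography. In coding theory it list decodes the Hadamard code, and in property testing it is the search counterpart of the linearity test \cite{BLR}.

Each of these problems has a version in which polynomials replace linear functions. The natural setting is then higher-order Fourier analysis \cite{Gow}. Its inverse theorems say that a function with large Gowers norm correlates with a polynomial phase. We want to find that phase as efficiently as in the linear case.

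\subsection*{Algorithmic $U^k$ inverse theorems}
Write $\partial_hf(x)=f(x+h)\overline{f(x)}$ and $\|f\|_{U^k}^{2^k}=\E_{x,h_1,\dots,h_k}\partial_{h_1}\cdots\partial_{h_k}f(x)$. Put $e(\theta)=e^{2\pi i\theta}$ and $e_p(a)=e(a/p)$. A \emph{non-classical polynomial} of degree at most $d$ is a map $\F_p^n\to\mathbb R/\mathbb Z$ whose additive derivatives of order $d+1$ vanish. It is \emph{classical} if it is an ordinary polynomial divided by $p$.

The main theorem of Kim, Li and Tidor \cite{KLT} assumes $\|f\|_{U^4}\ge\ep$. It finds a cubic phase with correlation $\eta$ using $\mathrm{poly}(n,1/\eta)$ queries, where $1/\eta=\exp(\text{quasi-poly}(1/\ep))$. We make $\eta$ polynomial and extend the theorem to all degrees.

\begin{theorem}[algorithmic polynomial inverse theorem]\label{thm:main}
Let $p$ be prime and $k\ge2$, with $p\ge k$ or $k\le4$. There are a constant $C=C(p,k)$ and a randomized algorithm with the following property. Given $0<\ep,\delta\le1/2$ and query access to a 1-bounded $f\colon\F_p^n\to\mathbb C$ with $\|f\|_{U^k}\ge\ep$, it runs in time $(n/\ep)^C\log(1/\delta)$. With probability at least $1-\delta$ it outputs a polynomial $P$ of degree at most $k-1$ such that
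\[|\E_xf(x)e(-P(x))|\ge\ep^C.\]
The polynomial is classical if $p>2$.
\end{theorem}

\subsection*{Self-correction for Reed--Muller codes}
The theorem gives a decoder that works far beyond the list decoding radius.

\begin{theorem}\label{thm:RM}
Let $p>d\ge1$ and $0<\ep\le1/2$. Suppose $f\colon\F_p^n\to\F_p$ agrees with a polynomial of degree at most $d$ on a $1/p+\ep$ fraction of points. In time $(n/\ep)^{O_{p,d}(1)}$ one can find, with probability at least $2/3$, a polynomial of degree at most $d$ that agrees with $f$ on a $1/p+\ep^{O_{p,d}(1)}$ fraction.
\end{theorem}

\subsection*{Quantitative bounds}
Both results come from a theorem on approximate homomorphisms. For a multilinear map $T$, which we also call a tensor, let
\[\|T\|=-\log_p\Pr_{\mathbf y}[T(\mathbf y)=0]\]
be its analytic rank. For a linear map this is the rank. For a vector, viewed as a map of no variables, it is $0$ or $\infty$. An \emph{additive quadruple} is a tuple $Q=(x,x+u,x+v,x+u+v)$, and we write $L(Q)=L(x)-L(x+u)-L(x+v)+L(x+u+v)$.

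\begin{theorem}\label{thm:tensor}
Fix any prime $p$ and $k\ge1$. Let $G_1,\dots,G_k,Z$ be $\F_p$-spaces of dimension at most $n$, and let $\T$ be the space of multilinear maps $G_2\times\dots\times G_k\to Z$. Suppose $s\ge1$, $A\subset G_1$, and $L\colon A\to\T$ satisfies
\[\E_Q\,1_{Q\subset A}\,p^{-\|L(Q)\|}\ge p^{-s}.\]
Given oracles for $A$ and $L$, in time $n^{O(1)}p^{O(s)}$ one can find, with probability at least $2/3$, an affine map $\Phi\colon G_1\to\T$ such that $\|L(h)-\Phi(h)\|=O(s)$ for at least $p^{-O(s)}|G_1|$ points $h\in A$.
\end{theorem}

\subsection{Comparison to previous work}
Tulsiani and Wolf \cite{TW} gave the first quadratic Goldreich--Levin algorithm. Bri\"et and Castro-Silva \cite{BC} find a quadratic phase on $\F_2^n$ within an additive $\ep$ of the optimal correlation, in time quasipolynomial in $1/\ep$. We do not match that additive guarantee. Arunachalam, Dutt, Grewal and Gupte \cite{ADGG} obtained polynomial time and polynomial correlation for quadratics over $\F_2$. They did so by making the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2} algorithmic. We know of no earlier published algorithm with polynomial bounds in degree three or more.

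On the existential side, Gowers and Mili\'cevi\'c \cite{GM} gave the first quantitative $U^4$ inverse theorem, and Tidor \cite{Tid} extended it to $p=2,3$. Mili\'cevi\'c obtained quasipolynomial bounds for $U^4$ \cite{Mil24} and then for all $U^k$ with $p\ge k$ \cite{Mil26}. Green and Peluse \cite{GP} recently proved polynomial bounds for $U^4$. Their key proposition is essentially the existential part of Theorem~\ref{thm:tensor} for $k=2$. They also report independent work of Albinhassan, Kelbel, Mercuri and Michalewski for $p\ge5$. We do not assume any of these inverse theorems.

Theorem~\ref{thm:main} does not cover the range $k\ge5$, $p<k$. There we still find a correlating multilinear form (Proposition~\ref{prop:form}), but we have not been able to convert it into a non-classical polynomial.

\medskip\noindent\textbf{Outline.}
Section 2 describes the ideas and Section 3 collects tools. Section 4 corrects errors of low rank. Section 5 treats functions of one variable, and Section 6 proves Theorem~\ref{thm:tensor}. Sections 7 and 8 prove Theorem~\ref{thm:main} in high and low characteristic. Section 9 proves Theorem~\ref{thm:RM}.

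\section{Ideas of proof}

The passage from Gowers norms to approximately multilinear maps follows \cite{Gow,GT,GM}. The work lies in Theorem~\ref{thm:tensor}. We prove it by reducing an instance with parameter $s$ to one with parameter $s/2$, at cost $p^{O(s)}$. There are three ingredients.

\begin{enumerate}
\item (Halving an error of low rank.) Suppose a matrix-valued function is additive up to errors of rank $R$. A formula involving boundedly many values reduces this to $R/2$. The shape of the correction, and the sixfold symmetry used to check it, are taken from the outline in \cite[Section 4]{GP}. Green and Peluse make certain subspaces exactly independent, using the Freiman--Ruzsa theorem. We make them nearly independent by passing to a quotient defined by a few random samples. This works over any field.

\item (Several variables.) We apply the formula in one variable over the function field of the variables already treated. We then differentiate at a random point to restore linearity. Differentiating a rational decomposition in this way is an idea of Cohen and Moshkovitz \cite{CM}; see also \cite{MZ,CY}. Iterating multiplies the error by $\eta$ using only $O(\log(1/\eta))$ random vectors.

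\item (One variable at a time.) A tensor of bounded analytic rank, with all but one of its inputs fixed, is a matrix of low rank for a dense set of those inputs. Reducing that rank by a factor $t^c$ multiplies the logarithm of the density by only $\log^{O(1)}t$. So we can treat the inputs in turn, and the losses never catch up with the gains. At the end only a loss of density in $G_1$ remains, and we repair it with sumsets.
\end{enumerate}

Our use of random evaluations to discard bad relations is a form of Gowers's dependent random choice \cite{Gow}, in the spirit of \cite{Mil24}. Lemma~\ref{lem:entropy} is a variant of the sum-and-fibre step of \cite{GGMT1}, and resembles polarization \cite{Ari}.

\section{Algorithmic tools}

We fix $p$ and $k$, and implied constants may depend on them. Logarithms and entropies are to base $p$. Vector spaces are over $\F_p$ unless another field is named, and random choices are uniform and independent unless stated otherwise.

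A function on a set $S$ is given by an oracle that also decides membership in $S$. When we build an oracle from a randomized procedure, we store its answers so that it defines a single function. Threshold conditions on densities, norms and Fourier coefficients are tested by sampling, with a constant factor of slack in the quantity estimated. Polynomially many samples make it negligibly likely that such a test errs at any point, and the slack affects only constants. The conclusions of our theorems can be tested in this way. It is therefore enough to succeed with inverse polynomial probability, and we may guess among polynomially many options.

A \emph{fibre} of $G_1\times\dots\times G_j$ is obtained by fixing all coordinates but one. A \emph{grid} is a product of $j$ additive quadruples. Its \emph{defects} under $\phi$ are the values $\phi(Q)$ on its axis-parallel quadruples. A quadruple or grid is \emph{respected} if it lies in the domain and its defects vanish.

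Let $F_i\subset G_i$ consist of at most $N$ points, namely some independent random points and possibly one random quadruple. If $S$ has density $\alpha$, then the Cauchy--Schwarz and Jensen inequalities, applied in each variable, give
\begin{equation}\label{eq:prod}
\Pr[F_1\times\dots\times F_j\subset S]\ge\alpha^{N^j}.
\end{equation}

The next lemma is a form of Lovett's positive correlation inequality \cite{Lov}.

\begin{lemma}\label{lem:pd}
Let $a,a'$ be nonnegative functions on a product of vector spaces, both positive definite in each variable separately. Then $\E aa'\ge\E a\,\E a'$.
\end{lemma}
\begin{proof}
In one variable, $\E aa'=\sum_\xi\hat a(\xi)\hat a'(\xi)\ge\hat a(0)\hat a'(0)$. Averaging over one variable preserves the hypothesis, so we can induct.
\end{proof}

The lemma applies to indicators of common zero sets of multilinear maps, each depending on some of the variables. Hence $\|T+T'\|\le\|T\|+\|T'\|$. Also, $b$-linear maps $T_1,\dots,T_m$ all vanish on a product of spans of $N$ random vectors with probability at least $p^{-N^b\sum\|T_i\|}$.

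We use two more simple facts. Fixing one input gives $p^{-\|T\|}=\E_yp^{-\|T(y)\|}$. If a multi-affine map vanishes on a set of density $\alpha$, then its multilinear part has norm at most $\log(1/\alpha)$. To see this, replace cosets of kernels by the kernels, one variable at a time.

We prove the following result together with Theorem~\ref{thm:tensor}. Call $\phi\colon S\to Z$ \emph{$\delta$-additive} if, whenever $U\subset S$ lies in a fibre and has density $\alpha$ there, $\phi|_U$ respects at least an $(\alpha\delta)^4$ fraction of the quadruples of that fibre.

\begin{theorem}\label{thm:multi}
Let $\delta\le1/2$, let $S\subset G_1\times\dots\times G_k$ have density at least $\delta$, and let $\phi\colon S\to Z$ be $\delta$-additive. In time $(n/\delta)^{O(1)}$ one can find, with probability at least $2/3$, a multi-affine map that agrees with $\phi$ on a subset of $S$ of density $\delta^{O(1)}$.
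\end{theorem}

\begin{remark}\label{rem:grid}
It suffices to assume instead that $\phi$ respects a $\delta$ fraction of grids. Indeed, keep the points that start at least a $\delta/2$ fraction of respected quadruples in each direction. They have density at least $\delta/2$. By H\"older's inequality for the Fourier transforms of the graphs, $\phi$ is $\delta/2$-additive on them.
\end{remark}

We write $d[X;Y]=\Ent[X'-Y']-\frac12\Ent[X]-\frac12\Ent[Y]$ for the Ruzsa distance, where $X',Y'$ are independent copies. It satisfies the triangle inequality. If $U_H$ is uniform on a subspace $H$ and $\pi$ is the quotient map by $H$, then
\begin{equation}\label{eq:dist}
2d[X;U_H]=\Ent[\pi X]+\bigl(\dim H-\Ent[X\mid\pi X]\bigr).
\end{equation}
We use the following published results.
\begin{itemize}
\item[(PFR)] \cite{GGMT1,GGMT2} Every $X$ has a subspace $H$ with $d[X;U_H]=O(d[X;X])$. A map that respects a $\delta\le1/2$ fraction of quadruples agrees with an affine map on a $\delta^{O(1)}$ fraction of points.
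\item[(BSG)] \cite[Appendix A]{GGMT1} If $Y=X_1+X_2$, then
\[\E_y\,d[(X_1|Y=y);(X_2|Y=y)]\le3\mathbf I(X_1:X_2)+2\Ent[Y]-\Ent[X_1]-\Ent[X_2].\]
\item[(SZ)] \cite{DKSS} A nonzero polynomial of degree $D$ has average multiplicity at most $D/q$ on $\F_q^m$.
\end{itemize}
Consider a matrix whose entries are polynomials of degree at most $b$, with generic rank $\rho$. A $\rho\times\rho$ minor vanishes at each point to order at least the drop in rank. So (SZ) shows that the matrix has average rank at least $(1-b/q)\rho$ on $\F_q^m$.

\begin{lemma}\label{lem:entropy}
Let $r=2d[X;U_H]$ and $N\ge12$. Take independent copies $X_1,\dots,X_N$ of $X$ and a random $g\in\mathrm{GL}_N(\F_p)$, and put $Y_i=\sum_\nu g_{i\nu}X_\nu$. There is $j\le N-2$ with the following property. If $X'$ is $Y_{j+1}$ conditioned on a sampled value of $(g,Y_1,\dots,Y_j,Y_{j+1}+Y_{j+2})$, then
\[\E\,d[X';X']=O(r/N),\qquad \E\,d[X';U_H]\le N\Ent[\pi X]+O(r).\]
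\end{lemma}
\begin{proof}
Let $h_i=\Ent[Y_i\mid g,Y_{<i}]$. The rows of $g$ are exchangeable, so $h_i$ is nonincreasing, and $\sum_ih_i=N\Ent[X]$. The values $\pi X_\nu$ determine the coset of every $Y_i$. Thus for each $m$,
\[\sum_{i\le m}h_i\le N\Ent[\pi X]+m\dim H\le m\Ent[X]+2Nr.\]
By monotonicity, $|h_i-\Ent[X]|\le8r$ for $N/4\le i\le3N/4$. So in this range there are consecutive terms with $h_{j+1}-h_{j+2}=O(r/N)$.

The law of $g$ is invariant under row operations. Hence, given $g$ and $Y_{\le j}$, each of $Y_{j+1}$, $Y_{j+2}$, $Y_{j+1}+Y_{j+2}$ has conditional entropy $h_{j+1}$. Any two of them have conditional mutual information $h_{j+1}-h_{j+2}$. Now (BSG) and the triangle inequality give the first bound. For the second, use $\E\,\Ent[X']=h_{j+2}$ and $\E\,\Ent[\pi X']\le N\Ent[\pi X]$.
\end{proof}

\section{Correcting errors of low rank}

We regard matrices as elements of $E\otimes E'$, with column space in $E$ and row space in $E'$. Random vectors that an algorithm draws once and reuses for all inputs are called \emph{pins}.

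\subsection{One variable}

\begin{lemma}\label{lem:one}
Let $E,E'$ be spaces over any field of characteristic $p$, and let $B$ be a finite $\F_p$-space. Let $M\colon B\to E\otimes E'$ satisfy $M(-x)=-M(x)$. Put $D(x,y)=M(x)+M(y)-M(x+y)$ and $R=\E\rk D(x,y)$. For every $t\ge1$ and every choice of operators allowed below, the output $M^\sharp$ of \texttt{correct} satisfies
\[\E\rk\bigl(M^\sharp(x)+M^\sharp(y)+M^\sharp(-x-y)\bigr)=O(R/t).\]
\end{lemma}

\algo{correct($M,t$)}{
\item Draw pins $b_1,\dots,b_t,b'_1,\dots,b'_{t^2},c\in B$ and integers $j\in[t]$, $j'\in[t^2]$.
\item Put $\mathcal C(u,v)=\col D(u,v)+\col D(u,-v)$ and
\[P(u)=\sum_{i\le j}\mathcal C(u,b_i),\qquad W=\sum_{i<i'\le j}\mathcal C(b_i,b_{i'})+\sum_{i\le j'}P(b'_i).\]
Define $P'(u)$ and $W'$ in the same way from row spaces.
\item Choose $\Pi\colon E\to E$ with $\Pi W=0$. For each $x$ choose $\pi_x\colon E\to P(x)$ that vanishes on $W+P(c)$ and has $(1-\pi_x)P(x)\subset W+P(c)$. Choose $\Pi',\pi'_x$ on $E'$ likewise, with $x+c$ in place of $c$.
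\item Put $\Gamma(x)=(\pi_x\otimes\pi'_x)D(x,c)$ and return $M^\sharp(x)=(\Pi\otimes\Pi')(M(x)-\Gamma(x))$.}

\begin{proof}
Since $M$ is odd, $\mathcal C(u,v)=\mathcal C(v,u)=\mathcal C(-u,v)$. We work in $E/W$ and $E'/W'$, where $\pi_x$ and $\pi_x'$ are well defined. Call a nonnegative random quantity \emph{small} if its expectation is $O(R/t)$.

\emph{Step 1: near independence.} Let $u_1,u_2,u_3$ be random. Write $P_a=P(u_a)$ and $V_{ab}=P_a+P_b+\mathcal C(u_a,u_b)$. For given $j,j'$ put
\[v(j,j')=\E\dim P_1,\qquad g(j,j')=\E\dim\bigl(V_{12}/(P_1+P_2)\bigr).\]
Then $v\le2tR$ is nonincreasing in $j'$, and $g\le2R$ is nonincreasing in $j$. So $v(j,j')-v(j,j'+2)$ and $g(j,j')-g(j+1,j')$ are small.

Treating $u_1,u_2$ as two further pins $b'$ gives $\E\dim(P_1+P_2+P_3)\ge3v(j,j'+2)$. In particular $\dim(P_1\cap P_2)$ is small. Now treat $u_3$ as the pin $b_{j+1}$. This shows that $\mathcal C(u_1,u_2)$ has expected dimension at least $g(j+1,j')$ modulo $V_{13}+V_{23}$. By symmetry,
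\[\E\dim(V_{12}+V_{13}+V_{23})\ge3v(j,j'+2)+3g(j+1,j'),\qquad \E\dim V_{ab}\le2v(j,j')+g(j,j').\]

Let $\Sigma$ be the addition map on $V_{12}\oplus V_{13}\oplus V_{23}$. Its kernel contains the space $\mathcal N$ spanned by the differences between the two copies of each $P_a$. We have $\dim\mathcal N=\sum_a\dim P_a-\dim\bigcap_aP_a$. The two inequalities above therefore show that $\dim(\ker\Sigma/\mathcal N)$ is small. The same holds for row spaces.

\emph{Step 2: a congruence.} Take $(u_1,u_2,u_3)=(x,y,c)$, and let $\lambda$ be the quotient map by $P(y)$. Consider the map $(\lambda,\lambda\pi_x,0)$ on $V_{12}\oplus V_{13}\oplus V_{23}$. Its rank on $\mathcal N$ is at most $\dim(P(x)\cap P(c))$, so its rank on $\ker\Sigma$ is small. Hence a single linear map $\alpha$ agrees, up to small rank, with $\lambda$ on $V_{12}$, with $\lambda\pi_x$ on $V_{13}$, and with $0$ on $V_{23}$.

Do the same for row spaces with the random triple $(x,x+y,x+c)$ and the quotient map $\lambda'$ by $P'(x+y)$, obtaining $\alpha'$. Apply $\alpha\otimes\alpha'$ to the identity
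\[D(x,y)-D(x,c)=D(y,-c)-D(x+y,-x-c).\]
Up to small rank, $\alpha$ kills the first term on the right and $\alpha'$ kills the second. Since $D(x,y)=-D(x+y,-x)$, the terms on the left have column spaces in $V_{12},V_{13}$ and row spaces in $V'_{12},V'_{13}$ respectively. We conclude that
\begin{equation}\label{eq:cong}
(\lambda\otimes\lambda')\bigl(D(x,y)-\Gamma(x)\bigr)\quad\text{has small rank.}
\end{equation}

\emph{Step 3: symmetry.} Put $z=-x-y$ and $\Delta=D(x,y)-\Gamma(x)-\Gamma(y)-\Gamma(z)$. This is symmetric in $x,y,z$, and any two of these are independent and uniform. Recall that $\Gamma(u)\in P(u)\otimes P'(u)$. So \eqref{eq:cong} shows that, for each ordering $(u,v,w)$ of $(x,y,z)$, the image of $\Delta$ in $E/P(v)\otimes E'/P'(w)$ has small rank.

The map $E\to E/P(u)\oplus E/P(v)$ has a kernel of small dimension. So the image of $\Delta$ in $E\otimes E'/P'(w)$ has small rank for each $w$. The same argument on the right shows that $\Delta$ has small rank. Finally, the matrix in the statement is $(\Pi\otimes\Pi')\Delta$.
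\end{proof}

\subsection{Several variables}
From now on $E,E'$ are $\F_p$-spaces and $l\le\max(k,2)$. For $M\colon B_1\times\dots\times B_l\to E\otimes E'$, let $R_i(M)$ be the expected rank of $M(\dots,x,\dots)+M(\dots,y,\dots)-M(\dots,x+y,\dots)$, where the displayed arguments are in position $i$.

\begin{lemma}\label{lem:step}
For each $i$ there is an operation $M\mapsto M^\flat$, using $O(1)$ pins and $O(1)$ values of $M$ per output, such that on average over the pins
\[R_i(M^\flat)\le\tfrac12R_i(M)+O\Bigl(\sum_{j<i}R_j(M)\Bigr),\qquad R_j(M^\flat)=O(R_j(M))\quad(j<i),\]
and $\E_w\rk(M^\flat(w)-M(w))=O(R_i(M))$.
\end{lemma}

\begin{proof}
Put $b=i-1$. Let $t$ be a large constant and let $q=p^e\in[t^4,pt^4)$. Fix a basis $\theta_1,\dots,\theta_e$ of $\F_q$ and draw pins $z_{j1},\dots,z_{je}\in B_j$ for each $j\le b$.

Fix the coordinates $x_j$, $j\ne i$, of the input. Define $\mathsf M(u)$ for $u\in B_i$ by putting $u$ in position $i$ of $M$, putting the formal combination $\sum_\nu\theta_\nu[z_{j\nu}]+\tau_j[x_j]$ in each position $j\le b$, and expanding multilinearly. This is a matrix over $\F_q[\tau_1,\dots,\tau_b]$. It is a sum of $(e+1)^b$ scalar multiples of values of $M$, and its coefficient of $\tau_1\cdots\tau_b$ is $M(\dots,x_b,u,\dots)$.

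For odd $p$, replace $\mathsf M$ by its odd part $(\mathsf M(u)-\mathsf M(-u))/2$, run \texttt{correct} over $K=\F_q(\tau)$, and take the odd part again. For $p=2$ just run \texttt{correct}. Call the result $\mathsf M^\sharp$.

We choose the operators by looking at $\tau=0$. Let $A_0,A_1,A_2$ be the matrices, formed by concatenating defects, whose columns generate $W$, $W+P(c)$ and $P(u)$. Choose a maximal set of columns of $A_1$ that is independent at $\tau=0$. Extend it maximally by columns of $A_2$, and then to a basis by standard vectors. Let $\pi_u$ fix the chosen columns of $A_2$ and kill the rest of this basis. Let $\Pi$ kill a maximal set of columns of $A_0$ that is independent at $\tau=0$, and fix complementary standard vectors. Treat rows in the same way.

All these operators are regular at $\tau=0$. To obtain $M^\flat$, take the coefficient of $\tau_1\cdots\tau_b$ in $\mathsf M^\sharp(u)$ and apply to each entry a fixed $\F_p$-linear map $\F_q\to\F_p$ sending $1$ to $1$.

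This last operation multiplies rank by at most $e2^b$. Indeed, a matrix of generic rank $\rho$ over a discrete valuation ring factors as $UV$ with inner dimension $\rho$, so its derivative has rank at most $2\rho$. Apply this to one $\tau_j$ at a time. The map to $\F_p$ costs a further factor $e$.

\emph{Distance.} The matrix $\mathsf M^\sharp(u)-\mathsf M(u)$ has expected rank $O_t(R_i(M))$. Here we use that $\mathsf M(u)+\mathsf M(-u)$ is a sum of two defects at random pairs. This gives the last claim.

\emph{Earlier directions.} The chosen columns do not depend on $x_1,\dots,x_b$. By the Leibniz rule, the coefficient of $\tau_1\cdots\tau_b$ is a sum of $O_t(1)$ matrix products. In each, exactly one factor depends on $x_j$, and that factor is a value of $M$, or its transpose, with $x_j$ in position $j$. So $R_j(M^\flat)=O_t(R_j(M))$.

\emph{Direction $i$.} For $A\in\{A_0,A_1,[A_1\,A_2]\}$, call $\rk_KA-\rk A(0)$ the \emph{drop} of $A$. By basis exchange, our operators differ from operators allowed in \texttt{correct} by rank at most a constant times the sum of the drops. So it remains to bound the drops.

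By (SZ), the average of $\rk A(\tau)$ over $\tau\in\F_q^b$ is at least $(1-b/q)\rk_KA$. Fix $\tau$ and write $\tau_j=\sum_\nu\tau_{j\nu}\theta_\nu$. The shifted pins $z_{j\nu}+\tau_{j\nu}x_j$ have the same law as the original ones. The matrix $A(\tau)$ differs from the matrix $A(0)$ built from the shifted pins by $O_t(1)$ defects of $M$ in directions $j\le b$, each at random arguments. Also $\E\rk_KA=O(t^3(e+1)^bR_i(M))$. So the expected drop is
\[O\bigl(t^3(e+1)^bR_i(M)/q\bigr)+O_t\Bigl(\sum_{j<i}R_j(M)\Bigr).\]
Lemma~\ref{lem:one} now gives $R_i(M^\flat)\le O\bigl((\log t)^{b+1}/t\bigr)R_i(M)+O_t(\sum_{j<i}R_j(M))$. Take $t$ large.
\end{proof}

\begin{proposition}\label{prop:local}
Let $0<\eta\le1/2$ and $0\le b<l$. There is an operation $M\mapsto M'$, using $O(\log(1/\eta))$ pins in each $B_i$, with the following properties when $M$ is linear in each of its first $b$ variables.
\begin{enumerate}
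\item $M'$ is also linear in each of its first $b$ variables.
\item $M'(w)$ is computed in polynomial time from $\eta^{-O(1)}$ values of $M$ alone. They are taken at points whose $i$th coordinates are prescribed linear combinations of $w_i$ and the pins in $B_i$.
\item Suppose $\E_w\rk(M(w)-\Psi(w))\le R$ for some multilinear $\Psi$. Then, on average over the pins, $\rk(M'(w)-\Psi(w))=O(R)$ for every fixed $w$. Likewise, the defect of $M'$ on every fixed triple $(x,y,x+y)$ or additive quadruple in a fibre has expected rank at most $\eta R$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $i=b+1,\dots,l$ in turn, apply Lemma~\ref{lem:step} in direction $i$ a total of $J_i$ times. Suppose that at the start of this round every $R_j$ is $O(R)$, and $\sum_{j<i}R_j=\ep$. At its end,
\[\sum_{j\le i}R_j=O(2^{-J_i}R+C^{J_i}\ep)\]
for a constant $C$. Summing a geometric series, the function has moved by expected rank $O(R+C^{J_i}\ep)$. The latter also bounds the growth of $R_j$ for $j>i$.

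In the first round $\ep=0$. Take $J_l$ to be a large multiple of $\log(1/\eta)$, and each $J_{i-1}$ a large multiple of $J_i$. We obtain $M_1$ with every $R_j(M_1)$ at most a small constant times $\eta R$, and with $\E_w\rk(M_1-\Psi)=O(R)$.

Draw one more pin $a_i\in B_i$ for each $i$. Let $M'(w)$ be the alternating sum of $M_1$ over the box $\prod_i\{a_i+w_i,a_i\}$. Each vertex of the box is uniform, which gives the first part of (3).

A defect of $M'$ on a fixed triple is a sum of $2^{l-1}$ terms $\pm M_1(Q)$. Here $Q$ is a random translate of a fixed quadruple, in a random fibre. In that fibre, for random independent $a,a'$, the expression
\[M_1(a+u)-M_1(a)-M_1(a'+u)+M_1(a')\]
is a difference of two defects at random pairs. Two uses of this bound the expected rank of $M_1(Q)$ by $4R_j(M_1)$. Finally, the defect on a quadruple is a difference of two defects on triples.
\end{proof}

\section{Finding affine structure}

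The next theorem is the case $k=1$ of Theorems~\ref{thm:tensor} and \ref{thm:multi}. For $p=2$, compare \cite{ADGG}. We need it for every prime.

\begin{theorem}\label{thm:affine}
Suppose $S\subset G$ and $\phi\colon S\to Z$ respects a $\delta\le1/2$ fraction of quadruples. In time $(n/\delta)^{O(1)}$ one can find, with probability at least $2/3$, an affine map that agrees with $\phi$ on $\delta^{O(1)}|G|$ points of $S$.
\end{theorem}

\begin{proof}
\emph{Step 1: small spaces.} Let $G=Z=\F_p^m$. We solve the problem deterministically in time $p^{O(m)}$, with an exponent of $\delta$ that does not depend on $m$.

The usual proof of the Balog--Szemer\'edi--Gowers theorem \cite{Gow} runs in time polynomial in the size of the set. It gives a subset $\Gamma$ of the graph with $|\Gamma|\ge\delta^{O(1)}p^m$ and $|\Gamma-\Gamma|\le\delta^{-O(1)}|\Gamma|$. Start with $X$ uniform on $\Gamma$.

Take $N$ to be a large constant. By (PFR), Lemma~\ref{lem:entropy} and Markov's inequality, one of the $p^{O(m)}$ conditioned variables $X'$ in that lemma satisfies
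\[d[X';X']\le d[X;X]/3,\qquad d[X;X']=O(d[X;X]).\]
We tabulate them all and replace $X$ by such a variable; estimating entropies to a small constant accuracy suffices. After $O(\log(m+1))$ rounds $d[X;X]$ is below a small constant. The tables have entries of $m^{O(1)}$ bits, and the total distance travelled is $O(\log(1/\delta))$.

By (PFR), \eqref{eq:dist} and Pinsker's inequality, $X$ is now within $1/10$ in total variation of the uniform law on a coset of a subspace $H$. We recover $H$ as the set of shifts that move $X$ by at most $1/2$ in total variation. Since $d[U_\Gamma;U_H]=O(\log(1/\delta))$, some coset of $H$ contains $\delta^{O(1)}\max(|H|,p^m)$ points of $\Gamma$. As $\Gamma$ is a graph, $|H\cap Z|\le\delta^{-O(1)}$. Split the coset into translates of a complement of $H\cap Z$ in $H$. The best translate extends to the graph of the required affine map.

Now let $\gamma\le1/2$, and let $\psi$ be any partial map on $\F_p^m$ with values in $\F_p^m$. Repeat the procedure on the points not yet covered, for as long as they contain a $\gamma^4$ fraction of respected quadruples. We get a list of $\gamma^{-O(1)}$ affine maps. Every affine map agrees with $\psi$ at no more than $\gamma p^m$ points where no listed map does.

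\emph{Step 2: large spaces.} By (PFR), $\phi$ agrees with an affine map on a set $S^*$ of density at least $\alpha=\delta^{O(1)}$. Let $M_0$ be its linear part. Let $m$ be a large multiple of $\log(1/\alpha)$, put $\gamma=\alpha/2m$, and draw $a\in G$ and $u_0\in\F_p^m$.

For linear maps $\mathbf x\colon\F_p^m\to G$ and $\mathbf z\colon Z\to\F_p^m$, compute the list for
\[\psi(u)=\mathbf z\,\phi(a+\mathbf x(u-u_0)).\]
Let $M(\mathbf x,\mathbf z)$ be the linear part of the first listed map that agrees with $\psi$ at $u_0$, or $0$ if there is none. (Selecting from a list by one point of advice is as in \cite{STV}.)

The point $u_0$ is independent of $a-\mathbf xu_0$, and hence of $\psi$ and the list. Two affine maps whose linear parts differ in rank more than $\rho$ agree on at most a $p^{-\rho}$ fraction of points. So for some $\rho=O(\log(m/\alpha))$,
\[\Pr\bigl[a\in S^*\text{ and }\rk(M(\mathbf x,\mathbf z)-\mathbf zM_0\mathbf x)>\rho\bigr]\le\gamma+\gamma^{-O(1)}p^{-\rho}\le\alpha/m.\]
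All ranks are at most $m$. So with probability at least $\alpha/2$ over $(a,u_0)$, we have $\E\rk(M-\mathbf zM_0\mathbf x)=O(\rho)$.

Apply Proposition~\ref{prop:local} with $l=2$, $b=0$, and $\eta$ a small multiple of $1/\rho$. With constant probability, $M'$ fails the linearity test in each variable with at most a small constant probability, and $\E\rk(M'-\mathbf zM_0\mathbf x)=O(\rho)$. Apply \cite{BLR} in one variable and then in the other, using that a nonzero linear map vanishes on at most half of its domain. This shows that $M'$ agrees with a bilinear map $M''$ on $99\%$ of inputs. We compute $M''$ by majority votes over random boxes.

Let $\Theta=M''-\mathbf zM_0\mathbf x$. For $u,v\in\F_p^m$, regard $v^\top\Theta u$ as a bilinear form in $(\mathbf x,\mathbf z)$. Then
\[\E_{u,v}\,p^{-\rk(v^\top\Theta u)}=\E_{\mathbf x,\mathbf z}\,p^{-\rk\Theta}\ge p^{-O(\rho)}.\]
By the choice of $m$, the pairs with $u=0$ or $v=0$ contribute less than half of this. So we can guess nonzero $u,v$ with $\rk(v^\top\Theta u)=O(\rho)$.

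Choose $u',v'$ with $u'\cdot u=v'\cdot v=1$. Restrict $v^\top M''u$ to $\mathbf x=xu'^\top$ and $\mathbf z=v'z$, where $x\in G$ and $z\in Z^*$. This gives a matrix $M_1$ with $\rk(M_1-M_0)=O(\rho)$. The function $\phi-M_1$ takes at most $p^{O(\rho)}$ values on $S^*$. So its value at a random point gives a suitable constant term with probability $\delta^{O(1)}$.
\end{proof}

Next we show how to improve the density of a tensor-valued function. For nonzero $c\in\F_p^N$ and $a\in G^N$, write $c\cdot a=\sum c_\nu a_\nu$ and $c\cdot\phi(a)=\sum c_\nu\phi(a_\nu)$. Call the coordinates of $a$, other than the first with $c_\nu\ne0$, its \emph{offsets}. The offsets and the value $y=c\cdot a$ determine $a$.

A \emph{random $N$-relation} is formed as follows. Choose a nonzero $c$, an additive quadruple $(y_1,\dots,y_4)$ and a partition of $\{1,2,3,4\}$, all at random. Choose random offsets for each block of the partition. These determine tuples $a^{(i)}$ with $c\cdot a^{(i)}=y_i$. The \emph{value} of the relation is the alternating sum of the four terms $c\cdot\phi(a^{(i)})$.

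\begin{lemma}\label{lem:dense}
Let $N$ be sufficiently large and $R\ge N$. Let $A\subset G$ have density at least $p^{-R}$, and let $\phi$ map $A$ to a space of tensors. Suppose that a random $N$-relation lies in $A$ and has a value of norm more than $\ep$ with probability at most $p^{-C_1NR}$, where $C_1$ is a large constant.

Then with probability $p^{-O(R)}$ we can construct a function $\phi'$ on a set $A'\subset G$, using $p^{O(NR)}$ calls to $\phi$ per value, such that
\[\E_Q\,1_{Q\subset A'}\,p^{-\|\phi'(Q)\|}\ge p^{-\ep-O(R/N)}.\]
Moreover, suppose an affine map is within norm $\lambda$ of $\phi'$ on a set of density $p^{-\lambda}$. Then we can guess, among $p^{O(R)}$ options, an affine map within norm $\lambda$ of $\phi$ on a set of density $p^{-\lambda-O(R)}$.
\end{lemma}

\algo{densify($\phi$)}{
\item Apply Lemma~\ref{lem:entropy} with $X$ uniform on $A$ and $H=G$, guessing $j$ and sampling the conditioning. Let $\mu$ be the law of $X'$ and let $c$ be row $j+1$ of $g$.
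\item Draw a random subspace $G_0$ of a guessed dimension $O(R)$. Draw a list of $\lceil p^{2R}\rceil$ random tuples of offsets from $A^{N-1}$.
\item Given $x$, sample $y(x)$ from $\mu$ conditioned on $x+G_0$. Use rejection sampling on $G^N$, with at most $p^{O(NR)}$ trials.
\item Find the first listed offsets that give $a\in A^N$ with $c\cdot a=y(x)$, and return $\phi'(x)=c\cdot\phi(a)$. If either search fails, then $x\notin A'$.}

\begin{proof}
Call $y$ \emph{popular} if random offsets from $A^{N-1}$ give $a\in A^N$ with probability at least $p^{-2R}$. The variable $Y_{j+1}$ is unpopular with probability at most $p^{-R}$. By Markov's inequality, with constant probability all of the following hold:
\begin{itemize}
\item $d[X';X']=O(R/N)$ and $\Ent[X']\ge\dim G-O(R)$;
\item $\mu$ gives mass $O(p^{-R})$ to the unpopular points;
\item $A^N$ has density $\Omega(p^{-NR})$ in the affine subspace of $G^N$ defined by the conditioning.
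\end{itemize}

By (PFR) there is a subspace $V$ with $d[X';U_V]=O(R/N)$, and its codimension is $O(R)$. By \eqref{eq:dist}, some coset $V+v$ has mass $p^{-O(R/N)}$ and conditional entropy at least $\dim V-O(R/N)$. The points of conditional mass at least $1/2|V|$ carry half the mass of this coset. By the entropy bound, they form a $p^{-O(R/N)}$ fraction of it. Discard the unpopular ones. For some $\beta=p^{-O(R/N)}$, we are left with $\beta|V|$ popular points of $V+v$, each of mass at least $\beta/|V|$.

Suppose $G_0$ is a complement of $V$, which has probability $\Omega(1/R)$. Let $y_0\colon G\to V+v$ be the affine projection along $G_0$. At most $\beta|V|/2$ cosets of $G_0$ have mass more than $2/\beta|V|$. So for a $\beta/2$ fraction of $x$, the point $y_0(x)$ is popular and $y(x)=y_0(x)$ with probability $\Omega(\beta^2)$. A popular point is reached by the list with probability at least $1/2$. Hence, with probability $\Omega(\beta^3)$, the set
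\[A^*=\{x\in A':y(x)=y_0(x)\}\]
has density $\Omega(\beta^3)$. It then contains an $\Omega(\beta^{12})$ fraction of all quadruples.

Call a quadruple of $G$ \emph{bad} if some four listed offsets turn it into a relation in $A$ whose value has norm more than $\ep$. By hypothesis and a union bound, the expected fraction of bad quadruples is at most $p^{O(NR)-C_1NR}$. So, except with probability $p^{-R}$, at most a $p^{-R}$ fraction of quadruples are mapped by $y_0$ to bad ones. This proves the displayed bound.

For the last claim, guess the most common value of $y(x)-x\in G_0$ and of the list index on the given set. Once these are fixed, $\phi'(x)=c_\nu\phi(c_\nu^{-1}(x+b))+T$ for known constants $b$ and $T$.
\end{proof}

\section{Finding multi-affine structure}

Let $k\ge2$, and assume Theorems~\ref{thm:tensor} and \ref{thm:multi} for all smaller values of $k$. A \emph{relation} on $G_1\times\dots\times G_j$ is a formal combination $\sum c_\nu w_\nu$ of points that every multi-affine map annihilates. Its \emph{value} under $\phi$ is $\sum c_\nu\phi(w_\nu)$. Quadruples and $N$-relations in a fibre are examples.

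\begin{lemma}\label{lem:hash}
Let $j<k$ and $R\ge1$, and let $\phi$ be defined on $S\subset G_1\times\dots\times G_j$. Let $\zeta$ be an efficiently samplable random linear map on the codomain of $\phi$, and put $|u|=-\log\Pr[\zeta u=0]$. Suppose that $\zeta\phi$ respects a random grid with probability at least $p^{-R}$.

Fix $\rho$ and any distribution on relations. With probability $\Omega(p^{-R})$ we can find $S_0\subset S$ of density $p^{-O(R)}$ such that a random relation lies in $S_0$ and has a value $u$ with $|u|>\rho$ with probability at most $p^{-\rho+O(R)}$. The implied constants do not depend on $\rho$ or on the distribution. Testing membership in $S_0$ takes one call to $\phi$.
\end{lemma}

\begin{proof}
With probability at least $p^{-R}/2$, the function $\zeta\phi$ respects a $p^{-R}/2$ fraction of grids. Apply Theorem~\ref{thm:multi} and Remark~\ref{rem:grid}, and let $S_0$ be the set where $\zeta\phi$ equals the resulting multi-affine map. The value of every relation in $S_0$ is killed by $\zeta$. A fixed value with $|u|>\rho$ is killed with probability less than $p^{-\rho}$. Markov's inequality finishes the proof.
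\end{proof}

Fix an instance $(A,L,s)$ of Theorem~\ref{thm:tensor}. Let $\T_j$ be the space of multilinear maps $G_{j+1}\times\dots\times G_k\to Z$. For $w=(h,x_2,\dots,x_j)$, write $L(w)\in\T_j$ for the partial evaluation of $L(h)$.

\begin{definition}
Let $1\le j<k$ and $S\subset A\times G_2\times\dots\times G_j$. Let $\phi\colon S\to\T_j$ satisfy $\|\phi(w)-L(w)\|\le R$ on $S$.
\begin{itemize}
\item $\phi$ is a \emph{$(j,R,\ep)$-approximation} if, with probability at least $p^{-R}$, a random grid lies in $S$ and all its defects $\Delta$ have $\|\Delta\|\le\ep$.
\item $\phi$ is a \emph{weak $(j,R,\ep)$-approximation} if the same holds with $\|\Delta(y)\|\le\ep$, where the probability is also over one random $y\in G_{j+1}$.
\end{itemize}
\end{definition}

By Lemma~\ref{lem:pd} and Jensen's inequality, $L$ itself is a weak $(k-1,O(s),0)$-approximation.

The next two lemmas involve a large parameter $t$. Their constructions take time $n^{O(1)}p^{O_t(R)}$ and succeed with probability $p^{-O_t(R)}$. They are also \emph{local}, in the following sense. After preprocessing, all queries to the new function with first coordinate $h$ can be answered by querying the old one at first coordinates in a set of size $p^{O_t(R)}$ computed from $h$ alone.

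\begin{lemma}\label{lem:slot}
There is a constant $c>0$ such that the following holds for large $t$. Suppose $R\ge t$, or $j=k-1$ and $R\ge1$. From a weak $(j,R,R/t)$-approximation one can construct a $(j,R\log^{O(1)}t,Rt^{-c})$-approximation.
\end{lemma}

Put $\eta=t^{-2c}$. Let $N=O(\log(1/\eta))$ be much larger than the number of pins in Proposition~\ref{prop:local}. For $i\le j$, identify $G_i$ with $G_i\times\{1\}$ inside $\hat G_i=G_i\oplus\F_p$. Multi-affine maps on the $G_i$ then become multilinear maps on the $\hat G_i$.

A \emph{frame} $\mathbf a$ consists of $N$ vectors $a_{i1},\dots,a_{iN}\in\hat G_i$ for each $i\le j$. It \emph{lies in} a set if all $N^j$ points $(a_{1\nu_1},\dots,a_{j\nu_j})$ do. For $\mathbf c=(c_1,\dots,c_j)\in(\F_p^N)^j$, put
\[\mathbf a(\mathbf c)=(c_i\cdot a_i)_{i\le j},\qquad \Psi_{\mathbf a}(\mathbf c)=\sum_{\nu_1,\dots,\nu_j}c_{1\nu_1}\cdots c_{j\nu_j}\,\phi(a_{1\nu_1},\dots,a_{j\nu_j}).\]
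A \emph{template} consists of a random nonzero $c'_i$ and random offsets for each $i$. Given $w$, it determines a frame $\mathbf a'$ with $\mathbf a'(\mathbf c')=w$.

\algo{reduce-rank($\phi$)}{
\item Obtain $S_0$ from Lemma~\ref{lem:hash}. Here $\zeta$ evaluates a tensor at $t$ random points that share their coordinate $y\in G_{j+1}$.
\item Draw a list of $\Lambda$ templates. For $w\in\prod_i\hat G_i$, let $\phi^*(w)=\Psi_{\mathbf a'}(\mathbf c')$ for the first template whose frame lies in $S_0$. Put $\phi^*(w)=0$ if there is none, or if some $w_i=0$.
\item View $\phi^*$ as a function of $\mathbf y\in G_{j+2}\times\dots\times G_k$ and $w$, with values in $\Hom(G_{j+1},Z)$. It is multilinear in $\mathbf y$. Apply Proposition~\ref{prop:local} to get $\phi'$, again with values $\phi'(w)\in\T_j$.
\item Return $\phi'$ restricted to $\{w\in S_0:\|\phi'(w)-\phi(w)\|\le C\rho\}$, for a suitable constant $C$.}

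\begin{proof}
We have $|\Delta|=-\log\E_yp^{-t\|\Delta(y)\|}$. By Lemma~\ref{lem:pd}, the hypothesis of Lemma~\ref{lem:hash} holds with parameter $O(R)$. Locality holds because the templates and pins are fixed in advance.

\emph{Step 1: good frames.} The \emph{grid of a frame} is the product of the quadruples $(a_{i1},a_{i2},a_{i3},a_{i2}+a_{i3}-a_{i1})$. By \eqref{eq:prod}, a random frame and its grid both lie in $S_0$ with probability at least $p^{-R_1}$, where $R_1=O(N^jR)$. Call such a frame \emph{good} if also
\begin{align*}
|\phi^*(\mathbf a(\mathbf c))-\Psi_{\mathbf a}(\mathbf c)|&\le\rho\quad\text{for all }\mathbf c,\\
|\phi(\mathbf a(\mathbf c))-\Psi_{\mathbf a}(\mathbf c)|&\le\rho\quad\text{for those $\mathbf c$ that give the grid.}
\end{align*}
We claim that, for suitable $\log\Lambda=O(R_1)$ and $\rho=O(R_1)$, a random frame is good with probability at least $p^{-R_1}/2$. This probability includes the choice of templates.

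Let $\gamma=p^{-R_1-2Nj}/10$ and $\Lambda=\lceil\gamma^{-2}\rceil$. Call $w$ \emph{poor} if a random template gives it a frame in $S_0$ with probability less than $\gamma$. Fix $\mathbf c$ with all $c_i\neq0$. Conditioned on $\mathbf c'=\mathbf c$, a template for $w$ produces a uniform frame with $\mathbf a'(\mathbf c)=w$. So the probability that $\mathbf a$ lies in $S_0$ and $\mathbf a(\mathbf c)$ is poor is at most $p^{Nj}\gamma$. Summing over $\mathbf c$ gives at most $p^{-R_1}/10$. A point that is not poor is missed by the list with negligible probability.

In every remaining case, each of the differences above is the value of a relation in $S_0$. That relation is determined by $\mathbf a$, $\mathbf c$ and at most one template. We apply Lemma~\ref{lem:hash} with the even mixture of the distributions of these relations. A union bound over $\mathbf c$ and the templates then proves the claim when $\rho$ is a large multiple of $R_1$.

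\emph{Step 2: restricting $\mathbf y$.} Fix a good frame, and let $\Delta$ range over the at most $2p^{Nj}$ differences above. Since $|\Delta|\le\rho$, the set $K_\Delta=\{y:\|\Delta(y)\|\le2\rho/t\}$ has density at least $p^{-\rho}/2$.

Choose $y_\Delta\in K_\Delta$ independently. Choose also random linear maps $\F_p^N\to G_i$ for $i\ge j+2$, and let $B$ be the product of their images. By Lemma~\ref{lem:pd}, all the tensors $\Delta(y_\Delta)$ vanish on $B$ with probability at least $p^{-\ep_1}$, where
\[\ep_1=4p^{Nj}N^k\rho/t\le R/\sqrt t.\]
The inequality holds if $c$ is small enough, since $p^N=\eta^{-O(1)}$.

So with probability at least $p^{-\ep_1}/2$ over the linear maps, each subspace $\{y:\Delta(y)|_B=0\}$ has density at least $p^{-\rho-\ep_1}/4$. In that case every matrix $\Delta(\cdot,\mathbf y)$ with $\mathbf y\in B$ has rank $O(\rho)$.

\emph{Step 3: correcting.} Use the frame and the linear maps to pull $\phi^*$ back to $(\F_p^N)^{k-1}$. The pullback is everywhere within rank $O(\rho)$ of the multilinear map $\Psi_{\mathbf a}$. By Proposition~\ref{prop:local}(2), correcting it with random pins in $\F_p^N$ gives the pullback of the function $\phi'$ built from the images of those pins.

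Let $\mathbf y$ be the image of the first basis vectors. By part (3) and Markov's inequality, the following event $\mathcal E$ has probability at least $3/4$ over the pins:
\begin{quote}
at $\mathbf y$, all defects of $\phi'$ on the grid of the frame have rank $O(\eta\rho)$, and $\phi'-\phi$ has rank $O(\rho)$ at every point of that grid.
\end{quote}
With probability at least $3/4$, in each coordinate space the pins and the first three basis vectors are linearly independent. For each such choice, their images under a random frame and random linear maps are uniform and independent.

We may therefore forget the frame and work with a uniform grid, uniform pins and a uniform $\mathbf y$. With probability $\Omega(p^{-R_1})$ over the templates, the grid and the pins for $w$, the grid lies in $S_0$ and $\mathcal E$ has probability $\Omega(p^{-\ep_1})$ over $\mathbf y$ and its pins.

By averaging, with probability $p^{-O(R_1)}$ the templates and all the pins have the following property. A $p^{-O(R_1)}$ fraction of grids lie in $S_0$ and satisfy $\Pr_{\mathbf y}[\mathcal E]=\Omega(p^{-\ep_1})$. Recall that $p^{-\|T\|}=\E_{\mathbf y}p^{-\rk T(\cdot,\mathbf y)}$. So on these grids $\|\phi'-\phi\|=O(\rho)$, and the defects of $\phi'$ have norm
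\[O(\eta\rho+\ep_1+1)\le Rt^{-c}\qquad\text{when }R\ge t.\]
If $j=k-1$ there is no variable $\mathbf y$, and the bound is $O(\eta\rho)\le Rt^{-c}$ for every $R$. Finally, $\rho$ and $R_1$ are both $R\log^{O(1)}t$.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $2\le j<k$ and $R\ge t$, with $t$ large. From a $(j,R,R/t)$-approximation one can construct a weak $(j-1,O(R),O(R/\sqrt t))$-approximation.
\end{lemma}

\begin{proof}
Put $N=\lceil\sqrt t\rceil$. Apply Lemma~\ref{lem:hash} with $\zeta$ the evaluation at $t$ independent points, so that $|\Delta|=t\|\Delta\|$. Its hypothesis holds by Lemma~\ref{lem:pd}. Let $\rho$ be a large multiple of $NR$. For the distribution, mix the $N$-relations in fibres of direction $j$ with the quadruples in fibres of the other directions. Note that $\rho/t=O(R/\sqrt t)$.

For a $p^{-O(R)}$ fraction of $w\in G_1\times\dots\times G_{j-1}$, the fibre of $S_0$ over $w$ satisfies the hypothesis of Lemma~\ref{lem:dense}, with parameters $O(R)$ and $\ep=\rho/t$. On such a fibre, apply that lemma and then Theorem~\ref{thm:tensor} for $k-j+1<k$ variables. Repeat until the result passes a test. We find an affine map $x\mapsto M(w)x+m(w)$ that is within norm $O(R/\sqrt t)$ of $\phi(w,x)$ on a subset of the fibre of density $p^{-O(R)}$.

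The new function is $w\mapsto M(w)\in\T_{j-1}$, defined where this search succeeds. Computing it involves only the fibre over $w$, so the construction is local. Let $S_1\subset S_0$ be the union of the subsets just found. It has density $p^{-O(R)}$.

If $(w,x),(w,x')\in S_1$, then $\|(M(w)-L(w))(x-x')\|=O(R)$. These differences $x-x'$ have density $p^{-O(R)}$, so $\|M(w)-L(w)\|=O(R)$.

By \eqref{eq:prod}, the product of a random grid in $j-1$ variables with a random pair $\{x,x'\}$ lies in $S_1$ with probability $p^{-O(R)}$. Only a negligible part of this probability involves a defect of $\phi$ of norm more than $\rho/t$. In the remaining cases, each defect $\Delta$ of $M$ on the grid has $\|\Delta(x-x')\|=O(R/\sqrt t)$.
\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
Let $t_*$ be a large constant, chosen below.

Suppose first that $s\le t_*$. Apply Lemma~\ref{lem:slot} to $L$ with $j=k-1$, taking $t$ so large that $Rt^{-c}<1$. In $\T_{k-1}$ the norm is the rank, so the resulting defects vanish. Theorem~\ref{thm:multi} for $k-1$ variables gives a multi-affine map into $\Hom(G_k,Z)$ that is within bounded rank of $L$ on a set of density bounded below. Let $\Phi(h)$ be its part that is multilinear in $x_2,\dots,x_k$. Then $\|\Phi(h)-L(h)\|$ is bounded on a subset of $A$ of density bounded below. All these bounds depend only on $p$, $k$ and $t_*$.

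Now let $s>t_*$. Start from the weak $(k-1,O(s),0)$-approximation $L$ with $t=t_*$, and apply Lemmas~\ref{lem:slot} and \ref{lem:linear} alternately. Each application multiplies $R$ by at most $\log^{O(1)}t_*$ and replaces $t$ by a fixed positive power of itself. We reach a $(1,R,R/t)$-approximation $\phi$ with
\[R=s\log^{O(1)}t_*,\qquad t\ge t_*^{\Omega(1)}.\]
Apply Lemmas~\ref{lem:hash} and \ref{lem:dense} to $\phi$, as in the proof of Lemma~\ref{lem:linear}. This gives an instance $\phi'$ of Theorem~\ref{thm:tensor} on the same spaces, with parameter $O(R/\sqrt t)$. We fix $t_*$ so that this is at most $s/2$, and solve the new instance recursively.

Suppose the recursive solution is within norm $\lambda$ of $\phi'$ on a set of density $p^{-\lambda}$. Lemma~\ref{lem:dense} then gives an affine map within norm $\lambda+R$ of $L$ on a subset of $A$ of density $p^{-\lambda-O(R)}$. So the loss satisfies $\lambda(s)\le\lambda(s/2)+O(s)$, and hence $\lambda(s)=O(s)$.

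It remains to bound the time. Let $\tau$ be the cost of one call to $L$, which returns a whole tensor. By locality, one call to $\phi'$ costs $p^{O(s)}(\tau+n^{O(1)})$. In particular, $\tau$ is not multiplied by a power of $n$. The parameters at successive levels sum to at most $2s$, so a call at any level costs $p^{O(s)}n^{O(1)}$. Preprocessing at each level makes $p^{O(s)}n^{O(1)}$ calls. The success probabilities multiply to $p^{-O(s)}$, and we repeat and test.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Here \emph{dense} means of density $\delta^{O(1)}$. For each $h\in G_1$ whose slice of $S$ is dense, the case $k-1$ gives a multi-affine map $F(h)$ that agrees with $\phi(h,\cdot)$ on a dense set. Let $S_1$ be the union of these sets, and let $L(h)$ be the multilinear part of $F(h)$.

Since $\phi$ is $\delta$-additive, it respects a dense set of the quadruples of direction $1$ inside $S_1$. Thus $F(Q)$ vanishes on a dense set for a dense set of $Q$. So $L$ satisfies the hypothesis of Theorem~\ref{thm:tensor} with $s=O(\log(1/\delta))$. Let $\Phi$ be the output, and put $\psi=\phi-\Phi$, which is again $\delta$-additive.

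Fix $h$ with $\|L(h)-\Phi(h)\|=O(s)$. Consider the probability that a random box with side vectors $\mathbf d\in G_2\times\dots\times G_k$ lies in the slice of $S_1$ at $h$. As a function of $\mathbf d$ it is positive definite in each variable, and by \eqref{eq:prod} its mean is $\delta^{O(1)}$. By Lemma~\ref{lem:pd}, a dense set of boxes lie in the slice and satisfy $(L(h)-\Phi(h))(\mathbf d)=0$. On these boxes the alternating sum of $\psi(h,\cdot)$ vanishes.

Guess the corner $\mathbf a$ of the boxes. Then for a dense set $S_2$ of points $(h,\mathbf x)$, all the following points lie in $S$ and
\[\psi(h,\mathbf x)=-\sum_{\emptyset\ne I\subset\{2,\dots,k\}}(-1)^{|I|}\psi(h,\mathbf x_{I^c},\mathbf a_I).\]
Each term on the right is a $\delta$-additive function of fewer than $k$ variables. Take the terms one at a time. Restrict the term to the points that have a dense set of extensions in $S_2$, and apply the theorem to it. Then remove from $S_2$ the points where the term differs from the multi-affine map found. The set $S_2$ stays dense, and at the end $\phi$ equals a known multi-affine map on it.
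\end{proof}

\section{Finding correlated polynomial phases}

Let $G=\F_p^n$. For a $d$-linear form $T$ on $G$, put
\[\Lambda(f,T)=\E_{x,h_1,\dots,h_d}\partial_{h_1}\cdots\partial_{h_d}f(x)\,e_p(-T(h_1,\dots,h_d))=\E_{w\in G^{d-1}}\bigl|\widehat{\partial_wf}(T(w,\cdot))\bigr|^2.\]
We define $\|T\|$ by viewing $T$ as a map $G^{d-1}\to G^*$, so that $p^{-\|T\|}=\E\,e_p(T)$.

\begin{proposition}\label{prop:form}
Let $p$ be any prime, $d\ge2$ and $\ep\le1/2$. If $f$ is 1-bounded and $\|f\|_{U^{d+1}}\ge\ep$, then in time $(n/\ep)^{O(1)}$ one can find, with probability at least $2/3$, a $d$-linear form $T$ with $\Lambda(f,T)\ge\ep^{O(1)}$.
\end{proposition}

\begin{proof}
We have $\|f\|_{U^{d+1}}^{2^{d+1}}\le\E_w\|\widehat{\partial_wf}\|_\infty^2$. So for some $\gamma=\ep^{O(1)}$, the Goldreich--Levin algorithm (\cite{GL}; see \cite[Section 4]{KLT} for this setting) gives a function $\phi$ on a set of density $\gamma$ with $|\widehat{\partial_wf}(\phi(w))|\ge\gamma$.

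Gowers's lemma \cite[Proposition 6.1]{Gow} states that if $F$ is 1-bounded and $\E_h1_U(h)|\widehat{\partial_hF}(\phi(h))|^2\ge\beta$, then $\phi|_U$ respects a $\beta^4$ fraction of quadruples. Hence $\phi$ is $\gamma^2$-additive. Theorem~\ref{thm:multi} gives a multi-affine $\Phi$ with $\E_w|\widehat{\partial_wf}(\Phi(w))|^2\ge\ep^{O(1)}$.

For any $F$, expanding the square gives
\[\E_h|\widehat{\partial_hF}(Mh+b)|^2=\E_{h'}\,e_p(-b\cdot h')\,|\widehat{\partial_{h'}F}(M^\top h')|^2,\]
which is largest when $b=0$. So we may replace $\Phi$ by its linear part in each variable in turn. Put $T(w,h)=\Phi(w)\cdot h$.
\end{proof}

Part (1) of the next lemma is the symmetry argument of Green and Tao \cite{GT}.

\begin{lemma}\label{lem:sym}
Let $f$ be 1-bounded with $\Lambda(f,T)\ge p^{-r}$.
\begin{enumerate}
\item $\|T-T^\pi\|=O(r)$ for every permutation $\pi$ of the variables.
\item $\Lambda(f,\sigma)\ge p^{-r-\|T-\sigma\|}$ for every $d$-linear form $\sigma$.
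\end{enumerate}
\end{lemma}

\begin{proof}
For a bilinear form $B$ and 1-bounded functions $b_i$, we have
\begin{equation}\label{eq:sym}
\bigl|\E_{x,y}b_1(x)b_2(y)b_3(x+y)e_p(B(x,y))\bigr|^4\le p^{-\rk(B-B^\top)}.
\end{equation}
Indeed, apply Cauchy--Schwarz in $x$, duplicating $y$, and substitute $z=x+y+y'$. The square of the average is then at most
\[\E_z\bigl|\E_{y,y'}g_z(y)\overline{g_z(y')}e_p(B(y,y')-B(y',y))\bigr|\le p^{-\rk(B-B^\top)/2},\]
where the $g_z$ are 1-bounded. Now fix all but two of the $h_i$, apply \eqref{eq:sym}, and average. This proves (1) for transpositions, and subadditivity gives the rest.

For (2), fix all but one coordinate $h$ of $w$. Then $|\widehat{\partial_wf}(T(w,\cdot))|^2$ has the form $|\langle W_hF,F\rangle|^2$, where $W_hF(x)=F(x+h)e_p(-B(h,x))$. This is positive definite in $h$, because $|\langle W_{h-h'}F,F\rangle|=|\langle W_hF,W_{h'}F\rangle|$. Apply Lemma~\ref{lem:pd} to this function and the indicator of $\{w:T(w,\cdot)=\sigma(w,\cdot)\}$.
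\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $p\ge k$]
We induct on $d=k-1$. The case $d=1$ is the Goldreich--Levin algorithm. For $d\ge2$, let $T$ come from Proposition~\ref{prop:form}, and put $\sigma=\frac1{d!}\sum_\pi T^\pi$. By Lemma~\ref{lem:sym} and subadditivity, $\Lambda(f,\sigma)\ge\ep^{O(1)}$.

The polynomial $P(x)=\sigma(x,\dots,x)/d!$ has $d$th derivative $\sigma$. Therefore
\[\|f\,e_p(-P)\|_{U^d}^{2^d}=\Lambda(f,\sigma)\ge\ep^{O(1)}.\]
Apply the induction hypothesis to $f\,e_p(-P)$ and add $P$ to the output. Repeat $O(\log(1/\delta))$ times and keep the candidate with the largest estimated correlation.
\end{proof}

\section{Low characteristic}

It remains to treat $p\le d\le3$. We follow \cite{Tid,KLT} in symmetrizing on a subspace. The following lemma finds that subspace efficiently; its first step is as in Lampert \cite{Lam}.

\begin{lemma}\label{lem:slice}
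Given a trilinear form $\Theta$ with $\|\Theta\|\le r$, where $r\ge1$, one can find in time $n^{O(1)}p^{O(r)}$ a subspace of codimension $O(r)$ on which $\Theta$ vanishes identically.
\end{lemma}

\begin{proof}
Sample $(x,y)$ uniformly subject to $\Theta(x,y,\cdot)=0$. The law of $x$ has density $p^{\|\Theta\|-\rk\Theta(x,\cdot,\cdot)}$. Relative entropy is nonnegative, so $\E\rk\Theta(x,\cdot,\cdot)\le r$, and likewise for $y$. Given $y$, the vector $x$ is uniform on $U_1=\{x:\Theta(x,y,\cdot)=0\}$. So with probability at least $1/2$, the space $U_1$ has codimension at most $4r$, and the matrices $\Theta(x,\cdot,\cdot)$ with $x\in U_1$ have average rank at most $4r$.

By (SZ), the generic rank $\rho$ of this space of matrices is at most $8r$. Also, a random member $M_0$ has rank at least $\rho/3$ with probability at least $1/4$. Restrict the second and third variables to the left and right kernels of $M_0$. This costs codimension at most $\rho$ in each.

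For an indeterminate $\tau$, the rank of $\tau M_0+M$ is at least $\rk M_0$ plus the rank of the restriction of $M$. So the generic rank falls to at most $2\rho/3$. Iterate until it is zero, and intersect the three subspaces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $k\le4$]
Let $T$ come from Proposition~\ref{prop:form}, and put $r=\log(1/\ep)+1$. By Lemma~\ref{lem:sym}(1), we can find a subspace of codimension $O(r)$ on which $T$ is symmetric. For $d=2$ take the kernel of $T-T^\top$, and for $d=3$ use Lemma~\ref{lem:slice}. Composing with a projection onto this subspace gives a symmetric $\sigma$ with $\|T-\sigma\|=O(r)$. So $\Lambda(f,\sigma)\ge p^{-O(r)}$.

If $p=d=3$, the map $x\mapsto\sigma(x,x,x)$ is linear. We compose with a projection onto its kernel.

If $p=2$ and $d=3$, the form $B(x,y)=\sigma(x,x,y)$ is bilinear. Fix the base point and $u=h_1+h_2$ in $\Lambda(f,\sigma)$. What remains is an average as in \eqref{eq:sym}, for the form $B(h_1,h_3)+\sigma(h_1,u,h_3)$. The second summand is symmetric, so $\rk(B-B^\top)=O(r)$. We compose with a projection onto the kernel of $B-B^\top$.

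In every case we still have $\Lambda(f,\sigma)\ge p^{-O(r)}$, by Lemma~\ref{lem:sym}(2). Moreover $\sigma/p$ is now the $d$th derivative of an explicit polynomial $P$, as computed in \cite[Section 7]{KLT}. Writing $|x_i|\in\{0,1\}$ for the lift of $x_i\in\F_2$, it is
\begin{align*}
p=d=2:\quad&\sum_{i<j}\sigma_{ij}\frac{|x_i||x_j|}2+\sum_i\sigma_{ii}\frac{|x_i|}4,\\
p=2,\ d=3:\quad&\sum_{i<j<l}\sigma_{ijl}\frac{|x_i||x_j||x_l|}2+\sum_{i<j}\sigma_{iij}\frac{|x_i||x_j|}4+\sum_i\sigma_{iii}\frac{|x_i|}8,\\
p=d=3:\quad&\frac13\Bigl(\sum_{i<j<l}\sigma_{ijl}x_ix_jx_l-\sum_{i\ne j}\sigma_{iij}x_i^2x_j\Bigr).
\end{align*}
Thus $\|f\,e(-P)\|_{U^d}\ge\ep^{O(1)}$, and we conclude by induction as before.
\end{proof}

\section{Application to self-correcting Reed--Muller codes}

\begin{proof}[Proof of Theorem~\ref{thm:RM}]
Suppose $f$ agrees with $P$ on a $1/p+\ep$ fraction of points. Then $\sum_{a\ne0}\E\,e_p(a(f-P))\ge p\ep$. So for some $a\ne0$,
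\[\|e_p(af)\|_{U^{d+1}}=\|e_p(a(f-P))\|_{U^{d+1}}\ge|\E\,e_p(a(f-P))|\ge\ep.\]
For this $a$, Theorem~\ref{thm:main} gives a polynomial $Q\colon\F_p^n\to\F_p$ of degree at most $d$ with $|\E\,e_p(af-Q)|\ge\ep^C$. The distribution of $f-Q/a$ is then at total variation distance at least $\ep^C/2$ from uniform. So it takes some value $b$ with probability at least $1/p+\ep^C/2p$. Try all $a$ and $b$, and return the polynomial $Q/a+b$ with the best estimated agreement.
\end{proof}

\end{document}
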